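# Finite models for smooth representations of $p$-adic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group over a non-archimedean local field of residue characteristic $p$. We prove that the category of smooth representations of $G$ over $\overline{\mathbb Z}[1/p]$ is a product of categories of twisted sheaves on finite categories, and that only finitely many such finite models occur. Nothing is assumed about $p$ or about the ramification of $G$.

The first part introduces a class of representations of compact subgroups, the polystable ones. The second part uses them to identify smooth representations with cosheaves on the Bruhat–Tits building.

As an application, $G$ has only finitely many blocks up to equivalence, with complex, $\ell$-modular or integral coefficients.

## Introduction

**1.** Let $F$ be a non-archimedean local field of residue characteristic $p$, and let $G$ be the group of $F$-points of a connected reductive group. Put $\Lambda=\overline{\mathbb Z}[1/p]\subset\mathbb C$. Let $R$ be a commutative $\Lambda$-algebra, for instance $\Lambda$, $\mathbb C$, $\overline{\mathbb Z}_\ell$ or $\overline{\mathbb F}_\ell$ with $\ell\ne p$. We study the category $\mathcal M_R$ of all smooth $R[G]$-modules.

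The depth zero part of $\mathcal M_R$ is governed by finitely many finite groups. It is glued, along Harish-Chandra restriction, from the representation categories of the reductive quotients of stabilizers in the building [SS], [MS1], [W], [L]. In higher depth the Schneider–Stuhler construction involves finite groups of unbounded size, and it depends on the choice of a level. Bezrukavnikov's thesis [B] names a functorial localization to the building as the ideal tool for homological questions. Vaintrob [V] later constructed a derived localization for split groups and complex coefficients.

Dat's functoriality principle [D2] predicts that positive depth brings no new complexity: every block should be equivalent to a depth zero block of an auxiliary group. This is known in the following cases.

- For $GL_n$ over $\mathbb C$ [BK], and for $GL_n$ and its inner forms over $\overline{\mathbb F}_\ell$ [Ch].
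- For tamely ramified groups with $p$ prime to the order of the Weyl group, over $\mathbb C$ [AFMO] and over $\Lambda$ [DF].

For classical groups with $p\ne2$, block decompositions are obtained in [HKSS]. All these works rest on explicit constructions of types. For general $G$ and $R=\mathbb C$, Solleveld [So] describes the modules of finite length through twisted graded Hecke algebras.

**2.** We show that for every $G$ the whole of $\mathcal M_R$ has a description of depth zero shape.

Let $\mathcal O$ be a category with finite Hom sets in which all endomorphisms are invertible, and write $\Gamma_b=\operatorname{End}(b)$. A *twist* $L$ on $\mathcal O$ is a family of free $\Lambda$-modules $L_f$ of rank one, indexed by the morphisms, with associative isomorphisms $L_{f'}\otimes L_f\cong L_{f'f}$. Twists are classified by $H^2(\mathcal O,\Lambda^\times)$.

A *twisted functor* $\mathcal F$ consists of $R$-modules $\mathcal F(a)$ and maps $L_f\otimes\mathcal F(a)\to\mathcal F(b)$ for $f:a\to b$, compatible with identities and composition. Put $N_f=\{n\in\Gamma_b: nf=f\}$. The isomorphisms $L_n\otimes L_f\cong L_f$ trivialize the twist over $N_f$, so $N_f$ acts on $\mathcal F(b)$. We call $\mathcal F$ a *sheaf* if all the maps
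$$L_f\otimes\mathcal F(a)\longrightarrow\mathcal F(b)^{N_f}$$
are bijective. Sheaves form a category $Sh_R(\mathcal O,L)$.

**Main Theorem.** *There is a family of finite categories with twists $(\mathcal O_{\mathfrak e},L_{\mathfrak e})$, independent of $R$, with the following properties.*

a) *There is a decomposition $\mathcal M_R=\prod_{\mathfrak e}\mathcal M_R^{\mathfrak e}$ with $\mathcal M^{\mathfrak e}_R\simeq Sh_R(\mathcal O_{\mathfrak e},L_{\mathfrak e})$.*

b) *The pairs $(\mathcal O_{\mathfrak e},L_{\mathfrak e})$ fall into finitely many isomorphism classes.*

The index $\mathfrak e$ runs over the conjugacy classes of the *stable data* defined in 2.3. One factor is the depth zero category. For it the twist is trivial, the $\Gamma_b$ are finite (possibly disconnected) reductive groups, and the $N_f$ are unipotent radicals. In every other factor the $\Gamma_b$ are subgroups of these same finite groups, and the $N_f$ are $p$-groups.

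**Corollary.** a) *For $R=\Lambda$, $\mathbb C$, $\overline{\mathbb Z}_\ell$ or $\overline{\mathbb F}_\ell$, the blocks of $\mathcal M_R$ fall into finitely many equivalence classes. There is a number $r$, depending only on $G$, such that every block is equivalent to a block of $G$ of depth at most $r$.*

b) *There is a constant $C$, depending only on $G$, such that for every $\ell\neq p$ the reduction modulo $\ell$ of any integral irreducible $\overline{\mathbb Q}_\ell$-representation has length at most $C$. Moreover $\sum_i\dim\operatorname{Ext}^i(V,V')\le C^2$ for all irreducible complex $V,V'$.*

Part a) is an analogue for $p$-adic groups of Donovan's conjecture on blocks of finite groups. We do not prove Dat's principle in its full form: the finite models are not identified with depth zero categories of reductive groups, and Langlands parameters play no role.

**3.** In chapter 1 we attach to a representation of a Moy–Prasad group at a point $x$ a cone of tangent directions at $x$. It consists of the directions whose unipotent radical has a nonzero fixed vector. The representation is *polystable* if, at every level of the filtration, each direction in the cone has an opposite in the cone. This carries to all levels the geometric invariant theory behind the unrefined minimal $K$-types of Moy and Prasad [MP]. The condition on opposites is Serre's complete reducibility [Se].

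In chapter 2 we show that the polystable parts of a smooth module form a cosheaf which resolves it, and that this construction is an equivalence of categories. For $GL_n$, coefficient systems built from types were introduced by Broussous and Schneider [BS]. The finite models record the multiplicity spaces of our cosheaves.

## 1. Polystable representations of compact subgroups

### Preliminaries and notations

**1.0.1.** Let $X$ be the enlarged building, and $G_x$ the stabilizer of $x\in X$. Consider an apartment $\mathcal A$, with maximal split torus $S$, centralizer $Z$ of $S$, and vector space $\mathfrak a=X_*(S)\otimes\mathbb R$.

For $\xi\in\mathfrak a$ let $M_\xi\supset Z$ be the Levi subgroup whose roots are those vanishing on $\xi$. Let $U_\xi$ be generated by the root groups with $\alpha(\xi)>0$. When $\xi$ is clear we write $M,U,\bar U$ for $M_\xi,U_\xi,U_{-\xi}$. For $\zeta\in\mathfrak a$ and $n\gg0$ we have
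$$U_{\zeta+n\xi}=U_\xi\cdot(U_\zeta\cap M_\xi).\tag{1}$$

For a Levi subgroup $M$, let $X_M\subset X$ be its building, and let $\mathfrak a_M$ be spanned by the cocharacters of its center. A vector $\xi\in\mathfrak a_M$ is *generic* if $M_\xi=M$.

**1.0.2.** Let $G_{x,t}$, $t>0$, be the Moy–Prasad groups. Put $G_{x,0}=G_x$, $G_{x,t+}=\bigcup_{s>t}G_{x,s}$ and $K_x=G_{x,0+}$. For a subgroup $H$ put $H_{x,t}=H\cap G_{x,t}$; Levi subgroups carry these induced filtrations. We use only the following properties, which hold for all $G$ ([BT, §6.4], [SS, I.2], [MS2]).

(F1) The $G_{x,t}$, $t>0$, are open pro-$p$ subgroups forming a basis at $1$. The filtration is decreasing and left continuous, with discrete jumps. We have $gG_{x,t}g^{-1}=G_{gx,t}$ and $[K_x,G_{x,t}]\subset G_{x,t+}$.

(F2) For $x\in\mathcal A$ and $t>0$, the group $G_{x,t}$ is the product, bijectively and in any order, of its intersections with $Z$ and with the root groups of the non-divisible roots. The first intersection does not depend on $x\in\mathcal A$.

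(F3) Choose an origin in $\mathcal A$. For $t\ge0$ the group $(U_\xi)_{x,t}$ is generated by the Bruhat–Tits groups $U_{\alpha,t-\alpha(x)}$ with $\alpha(\xi)>0$. The jumps of the filtrations $U_{\alpha,r}$ lie in $\frac1e\mathbb Z$ for some $e$.

In particular $M_{x,t}$ does not change when $x$ is translated by $\mathfrak a_M$. For $y=x+\epsilon\xi$ with $\epsilon>0$ small we have
$$G_{y,t}=\bar U_{x,t+}M_{x,t}U_{x,t}\quad(t>0),\qquad K_y=\bar U_{x,0+}M_{x,0+}U_{x,0}.\tag{2}$$
The groups $K_x$ and $U_{x,0}$ preserve types. So an element of either group which fixes a point fixes the closure of its facet.

**1.0.3.** Let $T_x$ be the tangent cone of $X$ at $x$. Its unit sphere is a finite spherical building, hence a CAT(1) space. The group $K_x$ acts trivially on $T_x$.

Any two vectors of $T_x$ lie in a common apartment, so their sum is defined. They are *opposite* if they are negatives of each other there. A *flat* is a linear subspace of an apartment of $T_x$.

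Two apartments of $X$ containing $\xi\in T_x$ are conjugate under $K_xU_{x,0}M_{x,0}$. If both contain $\pm\xi$, they are conjugate under $K_xM_{x,0}$. This follows from [BT, 7.4.9], and it has the following consequences.

- Changing the apartment conjugates $U_\xi$ by an element of $K_x$.
- The group $U_{x,0}$ is transitive on the opposites of $\xi$. If $\xi$ is tangent to the facet of $x$, its opposite is unique.
- The tangent cone $T_x^M$ of $X_M$, where $M=M_\xi$, is the union of the apartments of $T_x$ containing $\pm\xi$. It contains a neighbourhood of $\xi$.

**1.0.4.** An *affine root* is a function $\alpha+r$ on $\mathcal A$, where $r$ is a jump of the filtration $U_{\alpha,r}$. Cut $\mathcal A$ by the hyperplanes $\psi=0$ and $\psi=\psi'$, for affine roots $\psi,\psi'$ with different gradients. Cut it also by the hyperplanes on which a member of a fixed basis of the rational characters of $G$ has integral value.

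This gives a $G$-invariant locally finite decomposition of $X$ into bounded, relatively open convex polytopes, which we call *cells*. There are finitely many orbits of cells. Each cell $c$ lies in a facet, so $K_c=K_x$ ($x\in c$) is well defined. If $c'\subset\bar c$, then $K_{c'}$ is a normal subgroup of $K_c$.

**1.0.5.** For a pro-$p$ group $N$, let $\operatorname{Irr}N$ be the set of its smooth irreducible complex representations. The group algebra of a finite $p$-group over $\Lambda$ is a product of matrix algebras. So every $\rho\in\operatorname{Irr}N$ has a $\Lambda$-form, denoted by the same letter, and a smooth $R[N]$-module $V$ is the direct sum of the modules $\rho\otimes\operatorname{Hom}_N(\rho,V)$.

We say that $V$ *contains* $\rho$ if this summand is nonzero. In that case $V$ contains all constituents of the restriction of $\rho$ to an open subgroup. It also contains some irreducible representation lying over $\rho$, for any larger pro-$p$ group acting on $V$.

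### 1.1. Split representations

Fix $x\in\mathcal A$ and $\xi\in\mathfrak a$. Let $N$ be $G_{x,t}$ with $t>0$, or its intersection with a Levi subgroup containing $Z$. By (F2), $N$ is the product of $N\cap\bar U$, $N\cap M$ and $N\cap U$, in either order.

For a representation $\rho$ of $N$, write $\rho^U$ for the vectors fixed by $N\cap U$, and $e_U$ for the projector onto them. Call $\rho\in\operatorname{Irr}N$ *split along $\xi$* if $\rho^U\ne0$ and $\rho^{\bar U}\ne0$. The correspondence in part a) below is due to Dat [D1, §2]; see also [CMO].

**Lemma 1.1.1.** a) *The map $\rho\mapsto\rho^U$ is a bijection from the split representations onto $\operatorname{Irr}(N\cap M)$; denote its inverse by $i$. For split $\rho$ the map $e_{\bar U}:\rho^U\to\rho^{\bar U}$ is an isomorphism.*

b) *Let $N'=G_{y,s}\subset N=G_{x,t}$ with $y\in\mathcal A$. Let $\sigma'$ be a constituent of $\sigma\in\operatorname{Irr}(N\cap M)$ on $N'\cap M$. Then $i(\sigma)|_{N'}$ contains a copy of $i(\sigma')$ that is not killed by $e_U$.*

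c) *If $u\in U$ normalizes $N$, then $({}^u\rho)^U\cong\rho^U$ as $(N\cap M)$-modules. So if $\rho$ and ${}^u\rho$ are both split, they are isomorphic. The same holds for $\bar U$.*

d) *Let $\rho\in\operatorname{Irr}G_{x,t}$ and $s,s'\ge t$. If one $K_x$-conjugate of $\rho$ has nonzero $U_{x,s}$-fixed vectors and another has nonzero $\bar U_{x,s'}$-fixed vectors, then some $K_x$-conjugate has both. If $\rho=i(\sigma)$ and $\rho'$ is a $K_x$-conjugate with $\rho'^U\ne0$, then $\rho'^U$ is an $M_{x,0+}$-conjugate of $\sigma$.*

*Proof.* a) Let $W\subset\rho^U$ be a nonzero $(N\cap M)$-submodule. Its $(N\cap\bar U)$-translates span $\rho$, so $e_{\bar U}W=\rho^{\bar U}$. For split $\rho$ this shows that $\rho^{\bar U}$ is irreducible. By symmetry so is $\rho^U$, and $e_{\bar U}$ is an isomorphism between them.

Given $\sigma$, induce it from $N\cap M\bar U$ to $N$. The space of $U$-fixed vectors in the result is $\sigma$, so exactly one irreducible constituent has such vectors. By Frobenius reciprocity it is the only split $\rho$ with $\rho^{\bar U}\cong\sigma$.

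b) Take a copy of $\sigma'$ in $i(\sigma)^{\bar U}$. The $N'$-module it generates is a sum of irreducibles, each having $\sigma'$ among its $\bar U$-fixed vectors. By a), one of them is not killed by $e_U$. That one is split, so it is $i(\sigma')$.

c) The element $u$ normalizes $N\cap U$, and $[u,N\cap M]\subset N\cap U$.

d) Conjugation by $K_x\cap MU$ preserves the existence of $U_{x,s}$-fixed vectors, and likewise for $\bar U$. For the first claim, let $\rho$ have $U_{x,s}$-fixed vectors and let ${}^k\rho$ have $\bar U_{x,s'}$-fixed vectors. Write $k=\bar umu$. Then ${}^u\rho$ has both.

For the second claim write $\rho'={}^{um\bar u}\rho$. Then ${}^{\bar u}\rho$ is split, hence isomorphic to $\rho$ by c). Applying c) again gives $\rho'^U\cong{}^m\sigma$. □

**Lemma 1.1.2.** *If $\rho\in\operatorname{Irr}G_{x,t}$ is split along a generic $\xi\in\mathfrak a_M$, then it is split along every vector of $\mathfrak a_M$. The $M_{x,t}$-module $\rho^{U_\xi}$ does not depend on the generic vector $\xi$.*

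*Proof.* Every $U_\theta$ with $\theta\in\mathfrak a_M$ is contained in $U_{\xi'}$ for some generic $\xi'$. So it suffices to pass from $\xi$ to a vector $\xi'$ in an adjacent chamber of $\mathfrak a_M$. Let $\theta$ be a general point of their common wall, and put $M'=M_\theta$. Then
$$U_{\pm\xi}=U_{\pm\theta}(U_{\pm\xi}\cap M'),\qquad U_{\pm\xi'}=U_{\pm\theta}(U_{\mp\xi}\cap M').$$
Thus $\rho$ is split along $\theta$. The representation $\tau=\rho^{U_\theta}\cong\rho^{U_{-\theta}}$ of $M'_{x,t}$ is split along $\xi$. It follows that $\rho$ is split along $\xi'$, and that $\rho^{U_{\xi'}}=\tau^{U_{-\xi}}\cong\tau^{U_\xi}=\rho^{U_\xi}$. □

So for $x\in X_M$ and $\sigma\in\operatorname{Irr}M_{x,t}$ we have a well defined $i_x(\sigma)\in\operatorname{Irr}G_{x,t}$.

### 1.2. Convex cones

A cone $D\subset T_x$ is *convex* if it is closed under addition. It is *symmetric* if each of its vectors has an opposite in $D$. The next lemma is a version of results in [Se, §2].

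**Lemma 1.2.1.** *Let $D\subset T_x$ be a closed convex cone.*

a) *Suppose that $D$ contains $\pm\xi$, and let $M=M_\xi$. Then $D$ is symmetric if and only if $D\cap T_x^M$ is.*

b) *If $D$ is symmetric, any two of its vectors lie in a flat contained in $D$.*

*Proof.* We may assume that all vectors considered are nonzero, and we work on the unit sphere. There a local geodesic of length at most $\pi$ is a geodesic [BH, II.1.4]. Say that $D$ is *extendable at* $\xi$ if every geodesic in $D$ ending at $\xi$ can be prolonged inside $D$.

(i) *A symmetric $D$ is extendable at every point.* Take a point $\zeta$ on the geodesic, so close to $\xi$ that the segment $[\zeta,\xi]$ lies in a closed chamber. Let $\zeta'\in D$ be opposite to $\zeta$. In an apartment containing that chamber and $\zeta'$, the segment $[\xi,\zeta']$ prolongs $[\zeta,\xi]$. It lies in $D$ by convexity.

(ii) *If $\pm\xi\in D$ and $D$ is extendable at $\xi$, then every $\zeta\in D$ has an opposite in $D\cap T^M_x$.* This is clear if $\zeta$ is equal or opposite to $\xi$. Otherwise prolong $[\zeta,\xi]$ a little inside $D$, to a point $\zeta'\in T_x^M$. The half circle from $\xi$ through $\zeta'$ to $-\xi$ lies in $D\cap T_x^M$. Following it we obtain a local geodesic of length $\pi$ starting at $\zeta$. Its endpoint is the required opposite.

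Since $T_x^M$ contains a neighbourhood of $\xi$, extendability at $\xi$ means the same for $D$ and for $D\cap T_x^M$. So (i) and (ii) give a).

For b), let $\xi,\zeta\in D$. We may assume they are neither equal nor opposite. By (i) and closedness, the geodesic from $\xi$ through $\zeta$ extends inside $D$ to length $\pi$. An apartment containing an initial segment and the endpoint contains the whole geodesic. In it the endpoint is $-\xi$, so $\zeta\in T_x^M$ for $M=M_\xi$.

By a), $\zeta$ has an opposite in $D\cap T_x^M$. An apartment of $T_x^M$ containing both contains $\pm\xi$ and $\pm\zeta$. The span of these vectors lies in $D$. □

### 1.3. Polystability

**Definition 1.3.1.** Let $\rho\in\operatorname{Irr}G_{x,t}$ and $s\ge t>0$. Let $D_s(\rho)\subset T_x$ be the set of $\xi$ such that, for some apartment containing $\xi$, the representation $\rho$ has a nonzero vector fixed by $(U_\xi)_{x,s}$. Put $D(\rho)=D_t(\rho)$. We call $\rho$ *polystable* if $D_s(\rho)$ is symmetric for all $s\ge t$.

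The definition applies to $G_{x,t+}$, and in particular to $K_x$, since $G_{x,t+}=G_{x,t+\epsilon}$. For a representation $\sigma$ of $M_{x,t}$ it is applied to the group $M$, so that $D(\sigma)\subset T_x^M$.

In any given apartment, $\xi\in D_s(\rho)$ if and only if some $K_x$-conjugate of $\rho$ has a nonzero $(U_\xi)_{x,s}$-fixed vector. Hence $D_s(\rho)=D(\rho_s)$ for every constituent $\rho_s$ of $\rho$ on $G_{x,s}$.

The cones $D_s(\rho)$ grow with $s$, and equal $T_x$ for large $s$. They are closed, being finite unions of closed Weyl cones. By Lemma 1.1.1d), if $\pm\xi\in D(\rho)$ then a $K_x$-conjugate of $\rho$ is split along $\xi$.

**Proposition 1.3.2.** *Let $\rho\in\operatorname{Irr}G_{x,t}$. If $D_s(\rho)$ is symmetric for all $s>t$, then $D(\rho)$ is convex.*

*Proof.* By descending induction over the jumps we may assume that $D_{t+}(\rho)$ is convex. Let $\xi,\zeta\in D(\rho)$. By Lemma 1.2.1b) they lie in a flat $E\subset D_{t+}(\rho)$. Fix an apartment containing $E$, and let $M'$ be the Levi subgroup attached to a general vector of $E$, so that $E\subset\mathfrak a_{M'}$.

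After conjugating by $K_x$, we may assume that $\rho$ has a constituent $i_x(\sigma_+)$ on $G_{x,t+}$, with $\sigma_+\in\operatorname{Irr}M'_{x,t+}$. Choose $\sigma\in\operatorname{Irr}M'_{x,t}$ lying over $\sigma_+$, and put $\rho^0=i_x(\sigma)$. By Lemma 1.1.1b), $\rho^0$ also lies over $i_x(\sigma_+)$. Therefore
$$\rho\cong\rho^0\otimes\chi$$
for a character $\chi$ of the abelian group $G_{x,t}/G_{x,t+}$. By (F1), $K_x$ fixes all characters of this group. By (F2), the group is the direct product of its parts coming from $Z$ and from the root groups.

Let $\chi_\xi$ be the character equal to $\chi$ on the parts with $\alpha(\xi)>0$ and trivial on the others. We claim that
$$\rho^0\otimes\chi\ \text{ is $K_x$-conjugate to }\ \rho^0\otimes\chi\chi_\xi^{-1}.\tag{3}$$

Use $M,U,\bar U$ attached to $\xi$. Since $\xi\in D(\rho)$, the representation ${}^k\rho^0\otimes\chi$ has $U$-fixed vectors for some $k=um\bar u\in K_x$. Then so does ${}^{\bar u}\rho^0\otimes\chi$, and hence so does ${}^{\bar u}\rho^0\otimes\chi_\xi$. By Lemma 1.1.1c), the $\bar U$-fixed vectors of the last representation form the same $M_{x,t}$-module as those of $\rho^0$. Now $\rho^0$ is split along $\xi$ by Lemma 1.1.2. So Lemma 1.1.1a) gives ${}^{\bar u}\rho^0\otimes\chi_\xi\cong\rho^0$. Twisting by $\chi\chi_\xi^{-1}$ proves (3).

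Apply (3) first for $\xi$ and then for $\zeta$. We reach a character $\chi$ which is trivial on all parts with $\alpha(\xi)>0$ or $\alpha(\zeta)>0$. It is then trivial on $(U_{\xi+\zeta})_{x,t}$. Since $\rho^0$ is split along $\xi+\zeta$, we conclude that $\xi+\zeta\in D(\rho)$. □

**Proposition 1.3.3.** *Let $x\in X_M$, $\sigma\in\operatorname{Irr}M_{x,t}$ and $\rho=i_x(\sigma)$. Then $\rho$ is polystable if and only if $\sigma$ is. In that case $D(\sigma)=D(\rho)\cap T_x^M$.*

*Proof.* By Lemma 1.1.1b) and descending induction, we may assume that the constituents of both representations at level $t+$ are polystable. Then $D(\rho)$ is convex, and it contains $\mathfrak a_M$. By Lemma 1.2.1a) it suffices to prove the equality of cones. Fix a generic $\xi\in\mathfrak a_M$.

Let $\zeta\in D(\sigma)$. Since $\rho^U\cong\rho^{\bar U}\cong\sigma$, formula (1) gives $\zeta\pm n\xi\in D(\rho)$ for large $n$. By convexity $\zeta\in D(\rho)$.

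Conversely, let $\zeta\in D(\rho)\cap T^M_x$. Then $\zeta+n\xi\in D(\rho)$. By (1), for some $K_x$-conjugate $\rho'$ of $\rho$ the space $\rho'^U$ has a nonzero vector fixed by $U_\zeta\cap M_{x,t}$. Lemma 1.1.1d) gives $\zeta\in D(\sigma)$. □

Polystability of $\sigma$ is unaffected by translating $x$ along $\mathfrak a_M$. So $i_y(\sigma)$ is polystable either for all $y\in x+\mathfrak a_M$ or for none.

**Lemma 1.3.4.** *If $\rho\in\operatorname{Irr}G_{y,t}$ is polystable and $\xi$ is tangent to the cell of $y$, then $\pm\xi\in D(\rho)$.*

*Proof.* Each of $\pm\xi$ is the only opposite of the other. So for $s\geq t$ either both lie in $D_s(\rho)$ or neither does. Suppose neither lies in $D_t(\rho)$, and let $s$ be the largest level at which this happens. Then both $U_{y,\bullet}$ and $\bar U_{y,\bullet}$ jump at $s$.

By (F3), $s=\psi(y)=\psi'(y)$ for affine roots with $\psi$ increasing and $\psi'$ decreasing along $\xi$. The hyperplane $\psi=\psi'$ then passes through $y$ without containing its cell. This contradicts the definition of cells. □

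### 1.4. Existence and intertwining

**Theorem 1.4.1.** *Every nonzero smooth $R[G]$-module $V$ contains a polystable representation of $K_x$ for some $x\in X$.*

*Proof.* Let $I$ be the set of $t>0$ such that $V$ contains a polystable representation of some $G_{y,t}$. It contains all large $t$, because trivial representations are polystable. If $t\in I$, then $I$ contains all larger numbers, and also $t-\epsilon$ for small $\epsilon>0$. Let $t_0=\inf I$.

*Step 1: $V$ contains a polystable representation of some $G_{x,t_0+}$.* Take polystable $\rho_n\in\operatorname{Irr}G_{y_n,t_n}$ contained in $V$, with $t_n$ decreasing to $t_0$. Since $G$ acts cocompactly on $X$, we may assume that the $y_n$ lie in one apartment and converge to a point $x$.

Fix a large $n$ and put $y=y_n$. Then $x$ lies in the closure of the cell of $y$, and $G_{x,t_n}=G_{x,t_0+}\subset G_{y,t_n}$. Put $M=M_{y-x}$. By Lemma 1.3.4 we may assume, after conjugation, that $\rho_n=i_y(\sigma)$. Here $\sigma$ is a representation of $M_{y,t_n}=M_{x,t_0+}$. By Lemma 1.1.1b), $V$ contains $i_x(\sigma)$. This representation is polystable by Proposition 1.3.3.

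*Step 2: $t_0=0$.* Suppose $t=t_0>0$. Consider the triples $(M,x,\sigma)$, with $x\in X_M$ and $\sigma\in\operatorname{Irr}M_{x,t}$, such that $V$ contains $i_x(\sigma)$ and the constituents of $\sigma$ on $M_{x,t+}$ are polystable. By Step 1 there is such a triple with $M=G$. Choose one with $\dim M$ minimal, and put $\rho=i_x(\sigma)$. Its constituents on $G_{x,t+}$ are polystable by Proposition 1.3.3.

We claim that $D(\sigma)=\mathfrak a_M$. Otherwise (1) produces $\theta\in D(\rho)$ with $\dim M_\theta<\dim M$. Choose an apartment containing $\theta$ and an opposite of $\theta$ in $D_{t+}(\rho)$. Put $M'=M_\theta$, $U=U_\theta$, $\bar U=U_{-\theta}$. By Lemma 1.1.1d) we may assume that $\rho$ has nonzero $U_{x,t}$-fixed vectors and nonzero $\bar U_{x,t+}$-fixed vectors.

Let $y=x+\epsilon\theta$. By (2), $G_{y,t}$ is a normal subgroup of $G_{x,t}$, and $G_{x,t}=\bar U_{x,t}G_{y,t}$. So the constituents of $\rho$ on $G_{y,t}$ are conjugate under $\bar U_{x,t}$. Therefore all of them have $\bar U_{x,t+}$-fixed vectors. One of them also has $U_{x,t}$-fixed vectors, so it is $i_y(\lambda)$ for some $\lambda\in\operatorname{Irr}M'_{x,t}$.

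Let $\lambda_+$ be a constituent of $\lambda$ on $M'_{x,t+}$. By Lemma 1.1.1b), $i_x(\lambda_+)$ is a constituent of $\rho$ on $G_{x,t+}$. Hence $\lambda_+$ is polystable. So $(M',y,\lambda)$ is one of our triples, contrary to minimality. This proves the claim.

It follows that $\sigma$ is polystable, and hence so is $\rho$. Thus $t_0\in I$, and then $t_0-\epsilon\in I$, a contradiction. The theorem now follows from Step 1. □

**Proposition 1.4.2.** *Let $\eta\in\operatorname{Irr}K_x$ and $\eta'\in\operatorname{Irr}K_y$ be polystable, with a common constituent on $K_x\cap K_y$. Then the tangent vector at $x$ of the segment $[x,y]$ lies in $D(\eta)$.*

*Proof.* If all roots vanish on $y-x$, there is nothing to prove. Otherwise let $\delta$ be the least positive value of a root on $y-x$. Let $\theta\in T_x$ and $\theta'\in T_y$ be the tangent vectors of the segment at its two ends. We show that
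$$\theta'\in D_s(\eta')\ \Longrightarrow\ \theta\in D_{s'}(\eta)\quad\text{whenever } s'>0,\ s'\ge s-\delta.\tag{4}$$

Choose an opposite of $\theta'$ in $D_s(\eta')$. The segment, prolonged slightly beyond $y$ in that direction, is a geodesic and so lies in an apartment. In this apartment put $U=U_{y-x}$. Then $\eta'$ has nonzero $U_{y,s}$-fixed vectors. Their space is stable under $K_y\cap MU$, so its translates under $\bar U_{y,0+}$ span $\eta'$.

By (F3), $\bar U_{y,0+}\subset K_x$ and $U_{x,s'}\subset U_{y,s}$. Hence every constituent of $\eta'$ on $K_x\cap K_y$ has nonzero $U_{x,s'}$-fixed vectors. This proves (4).

The same implication holds with $x$ and $y$ exchanged. Start with $s$ large and apply the two implications alternately. After finitely many steps we get $\theta\in D_s(\eta)$ for all $s>0$. □

## 2. Localization and finite models

### Preliminaries and notations

An *equivariant cosheaf* $\mathcal V$ consists of $R$-modules $V_c$ indexed by the cells, together with maps $V_c\to V_{c'}$ for all $g\in G$ with $c'\subset g\bar c$. The maps are compatible with composition and identities, and the stabilizer of $c$ acts smoothly on $V_c$. For $z\in c$ we write $V_z=V_c$.

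The oriented cellular chain complex $C_*(X,\mathcal V)$ is a complex of smooth $G$-modules. Its homology is denoted by $H_*(\mathcal V)$.

The next lemma describes how polystable representations vary over the building.

**Lemma 2.0.1.** a) *Polystability of $\eta'\in\operatorname{Irr}K_y$ depends only on the cell of $y$.*

b) *Let $x$ lie in the closure of the cell of $y$, and put $U=U_{y-x}$. Then $\eta'$ is polystable if and only if it has nonzero $U_{x,0}$-fixed vectors and its constituents on $K_x$ are polystable. In that case its restriction to $K_x$ is multiplicity free.*

*Proof.* Put $M=M_{y-x}$. The formula (2) for $K_y$ holds here, because $y$ and $x+\epsilon(y-x)$ lie in the same cell.

Let $\eta'$ be polystable. By Lemma 1.3.4 and Proposition 1.3.3, $\eta'=i_y(\sigma)$ with $\sigma$ polystable. So $\eta'$ has $U_{x,0}$-fixed vectors, and its restriction to $K_x$ contains the polystable representation $i_x(\sigma)$. This constituent occurs once, since the $\bar U_{x,0+}$-fixed vectors of $\eta'$ form the irreducible module $\sigma$. The other constituents are its conjugates under $K_y\subset G_x$. This proves one direction of b). Taking $x$ in the cell of $y$ gives a).

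Conversely, suppose the two conditions hold. Then $y-x\in D(\eta)$ for some constituent $\eta$ on $K_x$. After changing the apartment we may assume that $x-y\in D(\eta)$ as well. Thus $\eta=i_x(\sigma)$ with $\sigma$ polystable. Now $\eta'$ is split, and $\sigma$ occurs in $\eta'^{\bar U}$. So $\eta'=i_y(\sigma)$, which is polystable. □

For a smooth $R[K_c]$-module $V$, let $\varepsilon_cV$ be the sum of its polystable isotypic components. Call an equivariant cosheaf *cartesian* if, whenever $c'\subset\bar c$, the map $V_c\to V_{c'}$ is an isomorphism onto $\varepsilon_cV_{c'}$. In particular $V_c=\varepsilon_cV_c$.

By Lemma 2.0.1, every $V\in\mathcal M_R$ gives a cartesian cosheaf
$$\operatorname{Loc}(V):\ c\longmapsto\varepsilon_cV.$$

### 2.1. The localization theorem

**Theorem 2.1.1.** *The functors $\operatorname{Loc}$ and $H_0$ are mutually inverse equivalences between $\mathcal M_R$ and the category of cartesian cosheaves. For a cartesian $\mathcal V$ we have $H_i(\mathcal V)=0$ for $i>0$.*

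*Proof.* Fix a cartesian $\mathcal V$, a point $x$, and a polystable $\eta\in\operatorname{Irr}K_x$. We shall prove that
$$\operatorname{Hom}_{K_x}(\eta,V_x)\xrightarrow{\ \sim\ }\operatorname{Hom}_{K_x}(\eta,H_0(\mathcal V)),\qquad \operatorname{Hom}_{K_x}(\eta,H_i(\mathcal V))=0\quad(i>0).\tag{5}$$

This implies the theorem. The second statement and Theorem 1.4.1 give $H_i(\mathcal V)=0$ for $i>0$. The first gives $\operatorname{Loc}H_0(\mathcal V)\cong\mathcal V$. For $V\in\mathcal M_R$, the kernel and cokernel of $H_0(\operatorname{Loc}V)\to V$ then contain no polystable representation, so they vanish by Theorem 1.4.1.

Let $Q=K_x\backslash X$. Since $K_x$ preserves types, closed cells of $X$ embed in $Q$, and $Q$ is a locally finite regular cell complex. We have
$$\operatorname{Hom}_{K_x}(\eta,C_*(X,\mathcal V))=C_*(Q,\mathcal G),$$
where $\mathcal G$ is the cosheaf with stalks $\mathcal G_z=\operatorname{Hom}_{K_x\cap G_z}(\eta,V_z)$.

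*Claim. Let $z\neq x$, and let $z^-\in[x,z)$ be close to $z$. Then $\mathcal G_{z^-}\to\mathcal G_z$ is bijective.*

The points $z$ and $z^-$ have the same stabilizer in $K_x$. So the map is injective. For surjectivity we must show that every nonzero $\phi\in\mathcal G_z$ takes values in $\varepsilon_{z^-}V_z$.

The existence of $\phi$ shows that $\eta$ has a common constituent with a polystable representation of $K_z$. By Proposition 1.4.2, the direction from $x$ to $z$ lies in $D(\eta)$. Choose an opposite direction in $D(\eta)$, and an apartment containing the segment prolonged beyond $x$ in that direction. Put $U=U_{x-z}$.

Then $\eta$ is spanned by the $\bar U_{x,0+}$-translates of $\eta^U$. Also $\bar U_{x,0+}\subset K_z$ and $U_{z,0}\subset K_x$. So $\phi(\eta)$ lies in the $K_z$-span of the $U_{z,0}$-fixed vectors of $V_z$. By Lemma 2.0.1b) these vectors lie in $\varepsilon_{z^-}V_z$, which is $K_z$-stable. The Claim follows.

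Let $\mathcal S$ be the sheaf on $Q$ with stalks $\operatorname{Hom}(\mathcal G_z,\mathbb Q/\mathbb Z)$. Its cohomology is dual to the homology of $\mathcal G$. So (5) says that restriction $R\Gamma(Q,\mathcal S)\to\mathcal S_x$ is an isomorphism.

Geodesics issuing from $x$ give a contraction $h:Q\times[0,1]\to Q$, with $h(\cdot,0)=x$ and $h(\cdot,1)=\mathrm{id}$. On each segment $\{z\}\times[0,1]$ the sheaf $h^*\mathcal S$ is constructible. By the Claim, all its generization maps to the left are bijective. So its cohomology on the segment is its stalk $\mathcal S_x$ at $0$.

By proper base change and the contractibility of $Q$, restriction to the point $(x,0)$ is an isomorphism $R\Gamma(Q\times[0,1],h^*\mathcal S)\to\mathcal S_x$. Restriction to $(x,1)$ is the same map, and it factors as
$$R\Gamma(Q\times[0,1],h^*\mathcal S)\to R\Gamma(Q\times\{1\},\mathcal S)\to\mathcal S_x .$$
The first arrow has the section $h^*$. Hence both arrows are isomorphisms, and (5) is proved. □

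**Remark 2.1.2.** The complex $C_*(X,\operatorname{Loc}V)$ is the complex of compactly supported sections of a complex of sheaves, made of the constant sheaves with fibre $\varepsilon_cV$ on the closed cells. So $\operatorname{Loc}$ gives an exact one-sided inverse to $R\Gamma_c$, of the kind asked for in [B]. Unlike the sheaves considered there, ours may have infinite-dimensional stalks when $V$ is not admissible.

### 2.2. The category $\mathcal O$

Consider the pairs $a=(c_a,\eta_a)$, where $c_a$ is a cell and $\eta_a$ is a polystable representation of $K_a=K_{c_a}$, taken up to isomorphism. Write $b\le a$ if $c_b\subset\bar c_a$ and $\eta_b$ occurs in $\eta_a$. The group $G$ acts on this poset, and $K_a$ fixes $a$.

Define a category $\mathcal O$ with these objects by
$$\operatorname{Hom}(a,b)=\{g\in G:\ b\le ga\}/K_a .$$
Composition is multiplication in $G$; it is well defined because $b\le ga$ implies $K_b\subset gK_ag^{-1}$. The Hom sets are finite, and their sizes are bounded, since there are finitely many orbits of cells. We have $\Gamma_b=J_b/K_b$, where $J_b$ is the stabilizer of $b$ in $G$.

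For $f=gK_a:a\to b$, let $g\eta_a$ be the corresponding summand of $\Lambda[G]\otimes_{\Lambda[K_a]}\eta_a$, and put
$$L_f=\operatorname{Hom}_{K_b}(\eta_b,g\eta_a).$$
By Lemma 2.0.1b) this is a projective $\Lambda$-module of rank one. It is free because $\Lambda$ is a Bézout domain. Its generators are the split injections, and a composite of split injections is split. So $L$ is a twist on $\mathcal O$.

**Proposition 2.2.1.** *The category of cartesian cosheaves is equivalent to $Sh_R(\mathcal O,L)$.*

*Proof.* Let $\mathcal V$ be an equivariant cosheaf with $V_c=\varepsilon_cV_c$ for all $c$. Put $\mathcal F(a)=\operatorname{Hom}_{K_a}(\eta_a,V_{c_a})$, so that $V_c=\bigoplus_{c_a=c}\eta_a\otimes\mathcal F(a)$.

Let $c'\subset g\bar c_a$. By Lemma 2.0.1b),
$$g\eta_a=\bigoplus_b L_{gK_a:a\to b}\otimes\eta_b,$$
where $b\le ga$ runs over the objects with $c_b=c'$. So giving the structure maps of $\mathcal V$ is the same as giving maps $L_f\otimes\mathcal F(a)\to\mathcal F(b)$. The compatibility with composition is the same on both sides. Thus such cosheaves are equivalent to twisted functors.

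It remains to compare the cartesian condition with the sheaf condition. Let $b\le a$, and let $f$ be the morphism represented by $1$. Then $N_f=(J_b\cap K_a)/K_b$. Since $\eta_b$ occurs once in $\eta_a$, Clifford theory shows that $\eta_a$ is induced from an extension of $\eta_b$ to $J_b\cap K_a$. This extension is what trivializes the twist over $N_f$. By Frobenius reciprocity,
$$\operatorname{Hom}_{K_a}(\eta_a,V_{c_b})=L_f^{-1}\otimes\mathcal F(b)^{N_f}.$$

The cartesian condition says that $\mathcal F(a)$ maps bijectively onto the left side, for all $b\le a$. This is the sheaf condition, because every morphism is an isomorphism followed by such an $f$. □

So $\mathcal M_R\simeq Sh_R(\mathcal O,L)$, and this category is a product over the connected components of $\mathcal O$. We now describe the components.

### 2.3. Stable data

**Definition 2.3.1.** A *stable datum* is a triple $\mathfrak d=(M,\mathcal E,\sigma)$. Here $M$ is a Levi subgroup, $\mathcal E=x+\mathfrak a_M$ with $x\in X_M$, and $\sigma\in\operatorname{Irr}M_{x,0+}$ is polystable with $D(\sigma)=\mathfrak a_M$.

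For $y\in\mathcal E$ the representation $i_y(\sigma)$ is polystable, and
$$D(i_y(\sigma))\cap T^M_y=\mathfrak a_M\tag{6}$$
by Proposition 1.3.3. By Lemma 1.3.4, the cell of $y$ is therefore contained in $\mathcal E$. So $\mathcal E$ is a union of cells.

The objects $(c,i_y(\sigma))$ with $y\in c\subset\mathcal E$ form a subposet $\mathcal P_{\mathfrak d}$. By Lemma 1.1.1b) it is isomorphic to the poset of cells of $\mathcal E$. We say that $\mathfrak d$ *passes through* these objects.

**Lemma 2.3.2.** a) *Every chain $a_0\ge a_1\ge\dots\ge a_n$ lies in some $\mathcal P_{\mathfrak d}$.*

b) *Two stable data passing through an object $a$ are conjugate by an element of $G$ that fixes $\bar c_a$ pointwise.*

*Proof.* a) Take $x\in c_{a_0}$, and write $\eta_{a_0}=i_x(\sigma)$ with $\dim M$ minimal. Suppose $D(\sigma)\ne\mathfrak a_M$. Then, in a suitable apartment of $X_M$, the cone $D(\sigma)$ contains $\pm\zeta$ with $\zeta\notin\mathfrak a_M$. By (1), $\eta_{a_0}$ is then split for a smaller Levi subgroup, which is impossible. So a stable datum passes through $a_0$.

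Suppose $\mathfrak d$ passes through $a_0,\dots,a_j$. Its representation on the cell $c_{a_{j+1}}$ is a constituent of $\eta_{a_j}$, and so is $\eta_{a_{j+1}}$. These two are conjugate under $K_{a_j}$, a group which fixes $a_0,\dots,a_j$. So a conjugate of $\mathfrak d$ passes through $a_0,\dots,a_{j+1}$.

b) Let $x\in c_a$ and $\eta=\eta_a$. Let the data be $(M_j,\mathcal E_j,\sigma_j)$, $j=1,2$, with generic vectors $\xi_j\in\mathfrak a_{M_j}$. By Lemma 1.2.1b) there is a flat $E\subset D(\eta)$ containing $\xi_1$ and $\xi_2$.

Choose $u_j\in(U_{\xi_j})_{x,0}$ carrying $-\xi_j$ to the opposite of $\xi_j$ in $E$. Then ${}^{u_j^{-1}}\eta$ is split along $\xi_j$, so it is isomorphic to $\eta$ by Lemma 1.1.1c). Thus the $u_j$-conjugate of the $j$-th datum still passes through $a$. Replacing the data by these conjugates, we get $\pm\xi_j\in E$.

Now $E\subset T_x^{M_j}$, so (6) gives $E\subset\mathfrak a_{M_j}$ for $j=1,2$. In particular an apartment of $X_{M_2}$ through $x$ contains $\pm\xi_1$. After conjugating the first datum by $K_x$, it is also an apartment of $X_{M_1}$. In this apartment $\xi_1\in\mathfrak a_{M_2}$ gives $M_2\subset M_1$, and $\xi_2\in\mathfrak a_{M_1}$ gives $M_1\subset M_2$.

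So $M_1=M_2$ and $\mathcal E_1=\mathcal E_2$. Finally $\sigma_1\cong\eta^U\cong\sigma_2$. All the elements used fix the closed facet of $x$. □

Each $\mathcal P_{\mathfrak d}$ is connected. So by Lemma 2.3.2 the components $\mathcal O_{\mathfrak e}$ of $\mathcal O$ correspond bijectively to the conjugacy classes $\mathfrak e$ of stable data. Every object of $\mathcal O_{\mathfrak e}$ is isomorphic to an object of $\mathcal P_{\mathfrak d}$, for any $\mathfrak d\in\mathfrak e$.

### 2.4. End of the proof: bounding the twist

Fix $\mathfrak d=(M,\mathcal E,\sigma)\in\mathfrak e$, and put $\mathcal P=\mathcal P_{\mathfrak d}$. Let $\mathcal N\subset G$ be the stabilizer of $\mathfrak d$. Choose an apartment $\mathcal A\supset\mathcal E$ of $X_M$ and a uniformizer $\varpi$. Put
$$A=\{\lambda(\varpi):\ \lambda\in X_*(S)\cap\mathfrak a_M\}.$$
This is a central subgroup of $M$ and a normal subgroup of $\mathcal N$. It acts freely on $\mathcal P$.

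Let $\mathcal T$ be the category with the objects of $\mathcal P$, whose morphisms $a\to b$ are the $t\in A$ with $b\le ta$. There is an obvious functor $\mathcal T\to\mathcal O_{\mathfrak e}$, and it is essentially surjective.

The cells of $\mathcal E$ modulo $A$ inject into the cells of $\mathcal A$ modulo $X_*(S)$. So $\mathcal T$ and $\mathcal O_{\mathfrak e}$ are equivalent to finite categories of size bounded independently of $\mathfrak e$. Replacing $\mathcal O_{\mathfrak e}$ by a skeleton, we obtain part a) of the Main Theorem from Theorem 2.1.1 and Proposition 2.2.1. We also see that, up to equivalence, *only finitely many functors $\mathcal T\to\mathcal O_{\mathfrak e}$ occur*.

It remains to control the twist. This needs an argument, since $H^2(\mathcal O_{\mathfrak e},\Lambda^\times)$ need not be finite a priori.

**Lemma 2.4.1.** *The pull-back of $L\otimes\mathbb C$ to $\mathcal T$ is trivial.*

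*Proof.* Fix a generic $\xi\in\mathfrak a_M$. For each $a\in\mathcal P$, identify the coinvariants of $\eta_a$ under $U\cap K_a$ with $\sigma$. Since $A$ is central in $M$, this also identifies the corresponding coinvariants of $t\eta_a$ with $\sigma$, for $t\in A$.

An element of $L_t\otimes\mathbb C=\operatorname{Hom}_{K_b}(\eta_b,t\eta_a)$ induces an endomorphism of $\sigma$, that is, a scalar. The resulting maps $L_t\otimes\mathbb C\to\mathbb C$ are compatible with composition. They are nonzero by Lemma 1.1.1b). □

**Lemma 2.4.2.** *The map $H_2(\mathcal T,\mathbb Z)\to H_2(\mathcal O_{\mathfrak e},\mathbb Z)$ has finite cokernel.*

*Proof.* Both groups are finitely generated, so we may work over $\mathbb Q$.

For a category $\mathcal C$ with finite Hom sets, let $s(\mathcal C)$ be the simplicial set whose $n$-simplices are the isomorphism classes of strings of $n$ composable arrows. Then $H_*(\mathcal C,\mathbb Q)=H_*(s(\mathcal C),\mathbb Q)$. To see this, consider the bisimplicial set formed by the nerves of the groupoids of such strings, as in [R]. In one direction its levels are nerves of categories equivalent to $\mathcal C$. In the other direction they are nerves of groupoids with finite automorphism groups, whose rational homology lies in degree $0$.

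Every string in $\mathcal O$ is isomorphic to one given by a chain $a_0\ge\dots\ge a_n$. Since $K_{a_0}\supset\dots\supset K_{a_n}$, two such strings are isomorphic exactly when the chains are $G$-conjugate.

By Lemma 2.3.2a), every chain in $\mathcal O_{\mathfrak e}$ is conjugate to a chain in $\mathcal P$. Suppose $g$ carries one chain in $\mathcal P$, beginning at $a_0$, to another chain in $\mathcal P$. Then $g\mathfrak d$ and $\mathfrak d$ both pass through $ga_0$. By Lemma 2.3.2b) some element of $\mathcal N$ agrees with $g$ on $\bar c_{a_0}$, and it too carries the first chain to the second. Therefore
$$s(\mathcal O_{\mathfrak e})=\mathcal N\backslash\operatorname{Nerve}(\mathcal P),\qquad s(\mathcal T)=A\backslash\operatorname{Nerve}(\mathcal P).$$

The second simplicial set is the nerve of a finite category, so $\mathcal N$ acts on it through a finite group. The quotient map by a finite group is surjective on rational homology. □

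**2.4.3. Proof of part b) of the Main Theorem.** The groups $\Lambda^\times\subset\mathbb C^\times$ are divisible. So the class of the twist is a homomorphism $H_2(\mathcal O_{\mathfrak e},\mathbb Z)\to\Lambda^\times$. By Lemma 2.4.1 it vanishes on the image of $H_2(\mathcal T,\mathbb Z)$. By Lemma 2.4.2 it is then a character of a finite group, and this group depends only on the functor $\mathcal T\to\mathcal O_{\mathfrak e}$. There are finitely many such functors, and finitely many characters for each. □

### 2.5. Application to representation theory

For $V\in\mathcal M_R$ let $\mathcal F_V$ be the corresponding sheaf, so that $\mathcal F_V(b)=\operatorname{Hom}_{K_b}(\eta_b,V)$. The factor $\mathcal M_R^{\mathfrak e}$ has the finitely generated projective generator
$$P_{\mathfrak e}=\bigoplus_b\operatorname{ind}_{K_b}^G(\eta_b\otimes R),$$
where $b$ runs over the isomorphism classes in $\mathcal O_{\mathfrak e}$. In particular the factor has bounded depth, with a bound independent of $R$.

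**2.5.1. Proof of Corollary a).** Each factor is a finite product of blocks. For $R=\mathbb C$ this follows from [Be2]. For $R=\Lambda$, and for $R=\overline{\mathbb Z}_\ell\subset\overline{\mathbb Q}_\ell\cong\mathbb C$, it follows because $\operatorname{End}P_{\mathfrak e}$ embeds in its complexification. For $R=\overline{\mathbb F}_\ell$ it follows because Hecke algebras of compact open subgroups, and hence $\operatorname{End}P_{\mathfrak e}$, are Noetherian [DHKM].

Choose one factor for each of the finitely many models, and let $r$ bound their depths. Every block is equivalent to a block of one of these factors. □

**2.5.2. Proof of Corollary b).** When $R$ is a field put $\|V\|=\sum_b\dim\mathcal F_V(b)$, the sum being over the isomorphism classes in $\mathcal O$. This number is additive in exact sequences, and it is positive for $V\ne0$.

For irreducible complex $V$ in a fixed factor, $\|V\|$ is bounded, by Bernstein's uniform admissibility theorem [Be1]. Since $\|V\|$ depends only on the sheaf, and there are finitely many models, we get one bound $C$ for all irreducible complex $V$. The same bound holds over $\overline{\mathbb Q}_\ell\cong\mathbb C$.

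The functors $\operatorname{Hom}_{K_b}(\eta_b,-)$ take a stable lattice to a lattice and commute with reduction. So reduction modulo $\ell$ preserves $\|V\|$. This bounds the length of the reduction by $C$.

For $R=\mathbb C$, the complex $C_*(X,\operatorname{Loc}V)$ is a projective resolution of $V$. Its $i$-th term is
$$\bigoplus_{\dim c_b=i}\operatorname{ind}_{J_b}^G\big(\eta_b\otimes\mathcal F_V(b)\otimes\mathrm{or}_b\big),$$
where $\mathrm{or}_b$ is the orientation character. So $\operatorname{Ext}^*(V,V')$ is the cohomology of a complex with terms
$$\bigoplus_{\dim c_b=i}\operatorname{Hom}_{\Gamma_b}\big(\mathcal F_V(b)\otimes\mathrm{or}_b,\ \mathcal F_{V'}(b)\big).$$
The total dimension of this complex is at most $\|V\|\,\|V'\|\le C^2$. □

**Remark 2.5.3.** For complex $V,V'$ of finite length, the last complex gives
$$\sum_i(-1)^i\dim\operatorname{Ext}^i(V,V')=\sum_b(-1)^{\dim c_b}\dim\operatorname{Hom}_{\Gamma_b}\big(\mathcal F_V(b)\otimes\mathrm{or}_b,\ \mathcal F_{V'}(b)\big).$$
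When $F$ has characteristic $0$ and $G$ has compact center, the left side is the elliptic pairing of the two characters, by Kazhdan's conjecture proved in [B] and [SS]. For irreducible representations of any depth, that pairing is thus a sum of boundedly many inner products of projective characters of finite groups of bounded order.

## References

[AFMO] J. Adler, J. Fintzen, M. Mishra, K. Ohara, *Reduction to depth zero for tame p-adic groups via Hecke algebra isomorphisms*, preprint, 2024.

[B] R. Bezrukavnikov, *Homological properties of representations of p-adic groups related to geometry of the group at infinity*, thesis, Tel Aviv, 1998; arXiv, 2004.

[Be1] J. Bernstein, *All reductive p-adic groups are tame*, Funct. Anal. Appl. 8 (1974).

[Be2] J. Bernstein, *Le "centre" de Bernstein* (rédigé par P. Deligne), in: Représentations des groupes réductifs sur un corps local, Hermann, 1984.

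[BH] M. Bridson, A. Haefliger, *Metric spaces of non-positive curvature*, Springer, 1999.

[BK] C. Bushnell, P. Kutzko, *Semisimple types in $GL_n$*, Compositio Math. 119 (1999).

[BS] P. Broussous, P. Schneider, *Simple characters and coefficient systems on the building*, arXiv:1402.2501.

[BT] F. Bruhat, J. Tits, *Groupes réductifs sur un corps local I*, Publ. Math. IHÉS 41 (1972).

[Ch] G. Chinello, *Blocks of the category of smooth ℓ-modular representations of GL(n,F) and its inner forms: reduction to level 0*, Algebra Number Theory 12 (2018).

[CMO] T. Crisp, E. Meir, U. Onn, *A variant of Harish-Chandra functors*, arXiv:1607.04486.

[D1] J.-F. Dat, *Finitude pour les représentations lisses de groupes p-adiques*, J. Inst. Math. Jussieu 8 (2009).

[D2] J.-F. Dat, *A functoriality principle for blocks of p-adic linear groups*, Contemp. Math. 691 (2017).

[DF] J.-F. Dat, J. Fintzen, *Parametrization and reduction to depth zero of $\overline{\mathbb Z}[1/p]$-blocks of tame p-adic groups*, arXiv:2602.12333.

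[DHKM] J.-F. Dat, D. Helm, R. Kurinczuk, G. Moss, *Finiteness for Hecke algebras of p-adic groups*, J. Amer. Math. Soc. 37 (2024).

[HKSS] D. Helm, R. Kurinczuk, D. Skodlerack, S. Stevens, *Block decompositions for p-adic classical groups and their inner forms*, arXiv:2405.13713.

[L] T. Lanard, *Equivalence of categories between coefficient systems and systems of idempotents*, Represent. Theory 25 (2021).

[MP] A. Moy, G. Prasad, *Unrefined minimal K-types for p-adic groups*, Invent. Math. 116 (1994).

[MS1] R. Meyer, M. Solleveld, *Resolutions for representations of reductive p-adic groups via their buildings*, arXiv:0902.4856.

[MS2] R. Meyer, M. Solleveld, *Characters and growth of admissible representations of reductive p-adic groups*, arXiv:0908.1489.

[R] C. Rezk, *A model for the homotopy theory of homotopy theory*, Trans. Amer. Math. Soc. 353 (2001).

[Se] J.-P. Serre, *Complète réductibilité*, Séminaire Bourbaki, exp. 932, Astérisque 299 (2005).

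[So] M. Solleveld, *Endomorphism algebras and Hecke algebras for reductive p-adic groups*, J. Algebra 606 (2022).

[SS] P. Schneider, U. Stuhler, *Representation theory and sheaves on the Bruhat–Tits building*, Publ. Math. IHÉS 85 (1997).

[V] D. Vaintrob, *Mirror symmetry on the Bruhat–Tits building and the K theory of a p-adic group*, thesis, MIT.

[W] H. Wang, *L'espace symétrique de Drinfeld et correspondance de Langlands locale II*, Math. Ann. 369 (2017).
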